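\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Dc}{\mathcal D}
\newcommand{\vep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title[Oriented long-range percolation]{The one-arm exponent for oriented long-range percolation below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82B27, 82B43}
\keywords{Oriented percolation, long-range percolation, hyperscaling, critical exponent}

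\begin{document}
\begin{abstract}
We study oriented percolation on $\Z^d\times\Z$ with edges that are heavy-tailed jointly in space and time, with tail indices $\sigma,\kappa\in(0,1)$. Put $D=d/\sigma+1/\kappa$. For $D\ne3$ we prove that the critical volume exponent is $\delta=\max\{2,(D+1)/(D-1)\}$ and that the one-arm exponent is $\sigma/\delta$. We also determine the critical and subcritical two-point function. The estimates hold up to constants and need no small parameter. For $D<3$ they give exact non-mean-field exponents for directed percolation in $1+1$ dimensions, with the values predicted by field theory.
\end{abstract}
\maketitle

\section{Introduction and main result}

Hulshof \cite{Hul} showed that the one-arm exponent of long-range percolation with tail index $\alpha$ is $\frac12\min\{4,\alpha\}$ in the mean-field regime. Below the upper critical dimension a cluster interacts with itself on every scale, and other exponents appear. For unoriented long-range percolation several of them are now known, through the work of Hutchcroft \cite{Hut22,Hut24,HutII}. For oriented percolation, the basic model of an epidemic at its threshold, we know of no published proof of the value of a non-mean-field exponent. This paper computes such exponents for a two-parameter family of models.

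Informally, an infected site of $\Z^d$ passes the infection over a distance $r$ at a rate of order $r^{-\sigma}$, and such a transmission takes a time of order $r^{\sigma/\kappa}$. Here is the simplest case of our result.

\begin{thm*}
Let $\frac23<\alpha<1$. On $\Z\times\Z$, open the edge from $(y,s)$ to $(y+x,s+t)$, for $t\ge1$, with probability $1-\exp(-\beta(|x|+t)^{-2-\alpha})$. At the critical point the cluster of the origin has at least $n$ vertices with probability of order $n^{-(2-\alpha)/(2+\alpha)}$, and it reaches distance $r$ with probability of order $r^{-\alpha(2-\alpha)/(2+\alpha)}$.
\end{thm*}

We turn to the general model. Fix $d\ge1$ and $\sigma,\kappa\in(0,1)$. For $z=(x,t)\in V:=\Z^d\times\Z$ write $t(z)=t$, let $|x|$ be the supremum norm, and put
\[
\|z\|:=\max\{|x|^\sigma,|t|^\kappa\},\qquad B_r:=\{z:\|z\|\le r\},\qquad D:=\frac d\sigma+\frac1\kappa .
\]
The function $\|\cdot\|$ satisfies the triangle inequality, and all distances refer to it. The set $B_r$ is a rectangular box, and $|B_r|\asymp r^D$ for $r\ge1$.

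\begin{defn}\label{def}
Let $J:V\to[0,\infty)$ satisfy $J(z)=0$ for $t(z)\le0$ and $J(z)\asymp\|z\|^{-D-1}$ for $t(z)\ge1$. Under $\P_\beta$ each oriented edge $(y,z)$ is open, independently, with probability $1-e^{-\beta J(z-y)}$. We call $\beta J(z-y)$ its rate.
\end{defn}

The spatial and temporal marginals of $J$ decay like $|x|^{-d-\sigma}$ and $t^{-1-\kappa}$. We write $y\to z$ if an open oriented path, possibly of length zero, leads from $y$ to $z$. Let $\Oc:=\{z:0\to z\}$ and $\chi:=\E_\beta|\Oc|$, and let $\beta_c:=\inf\{\beta:\P_\beta(|\Oc|=\infty)>0\}$. Then $0<\beta_c<\infty$, since $J$ is summable and the model contains nearest-neighbor oriented percolation.

\begin{thm}[Critical exponents]\label{main}
Suppose that $D\ne3$, and put
\[
\delta:=\max\Big\{2,\frac{D+1}{D-1}\Big\}.
\]

(a) For $r\ge1$,
\[
\P_{\beta_c}(0\to\{|x|>r\})\asymp r^{-\sigma/\delta}\qquad\text{and}\qquad \P_{\beta_c}(0\to\{t>r\})\asymp r^{-\kappa/\delta}.
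\]

(b) For $n\ge1$ we have $\P_{\beta_c}(|\Oc|\ge n)\asymp n^{-1/\delta}$.

(c) Uniformly in $\beta\in[\beta_c/2,\beta_c]$ and $z\neq0$,
\[
\P_\beta(0\to z)\le C\,\frac{(\|z\|\wedge\chi)^2}{\|z\|^{D+1}}.
\]
A matching lower bound holds when $t\ge1$ and $|x|^\sigma\le t^\kappa$. In particular, the critical two-point function is of order $\|z\|^{1-D}$ in this region.
\end{thm}

Several comments are in order.

\begin{rk}
Janssen, Oerding, van Wijland and Hilhorst \cite{JOWH} argued that a L\'evy term in the field theory of directed percolation is not renormalized. Adamek, Keller, Senftleben and Hinrichsen \cite{AKSH} applied this idea to heavy tails in both space and time; see also the review \cite{Hin}. They predicted the upper critical dimension $d=3\sigma-\sigma/\kappa$, which is $D=3$, and two exact scaling relations below it. Given hyperscaling, these amount to $\gamma=\sigma\nu_\perp=\kappa\nu_\parallel$ and lead to $\delta=(D+1)/(D-1)$. Part (b) confirms this value. Part (c) confirms the two relations, because the critical power law ends at distance $\chi^{1/\sigma}$ and time $\chi^{1/\kappa}$.
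\end{rk}

\begin{rk}
The main content of the theorem is the case $D<3$, that is, $d=1$ and $1/\sigma+1/\kappa<3$. The case $D>3$ follows from established methods and is included to exhibit the transition. Mean-field behavior of spread-out long-range oriented percolation with unit time steps is due to Chen and Sakai \cite{CS}.

We do not treat $D=3$, where logarithmic corrections are expected, or $\sigma\ge1$, and we do not compute $\gamma$. We also need the tail of $J$ to be heavy jointly in space and time. The model simulated in \cite{AKSH} has independent jumps and waiting times. It should have the same value of $\delta$, but our proof does not cover it, nor the model of \cite{CS}.
\end{rk}

\begin{rk}\label{rk:idea}
The closest rigorous result is Hutchcroft's theorem \cite{HutII} that $\delta=(d+\alpha)/(d-\alpha)$ for the unoriented model on $\Z^d$ with $d/3<\alpha<1$. His arguments use that clusters partition the lattice. In an oriented model a large connection has an incoming and an outgoing volume, and saturation of the long edges restricts only their product. Time reversal does not make the two comparable, since lopsided connections could occur together with their mirror images.

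Our proof therefore has two parts. We first bound the probability that one ghost field is connected to another, using a two-sided Hamilton--Jacobi inequality. We then show that lopsided connections, glued to their mirror images, would violate this bound.
\end{rk}

\begin{rk}
Several ingredients are borrowed. The upper half of the Hamilton--Jacobi inequality is a two-field version of an inequality of Aizenman and Barsky \cite{AB}. Lemma \ref{lower} follows B\"aumler and Berger \cite{BB} and Duminil-Copin and Tassion \cite{DT}, and Lemma \ref{pointwise} is in the spirit of \cite{Hut24}. That a single long edge decides the one-arm event is the mechanism found in \cite{HHH,Hul}.
\end{rk}

\subsection{Notation and definitions}
Throughout, $\beta\in[\beta_c/2,\beta_c]$, and we omit it from the notation. Constants $c,C$ may change between occurrences and depend only on $d,\sigma,\kappa$ and $J$.

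We write $\Oc(A)$ for the set of vertices that can be reached from $A$, and $\Ic(A)$ for the set of vertices from which $A$ can be reached. A subscript, as in $\Oc_\Lambda(A)$, confines the paths to $\Lambda$. Put
\[
\chi(m):=\E[|\Oc|\wedge m],\qquad G(r):=\E|\Oc_{B_r}(0)|,\qquad \zeta:=1-\frac1\delta=\max\Big\{\frac12,\frac2{D+1}\Big\}.
\]
The map $(y,z)\mapsto(-z,-y)$ on edges preserves $\P$ and exchanges $\Oc$ and $\Ic$. We call it \emph{reversal}. A \emph{ghost set of intensity $h$} contains each vertex with probability $1-e^{-h}$, independently of everything else.

For $\ell\ge1$ let $L:=\lceil\ell^{1/\kappa}\rceil$ and $E_\ell:=\{(x,t):|x|^\sigma\le\ell,\ L\le t\le2L\}$. Then $|E_\ell|\asymp\ell^D$, and there is $c_0>0$ such that
\begin{equation}\label{block}
\ell\le\|e\|\le4\ell\quad\text{and}\quad \beta J(e)\ge\frac{c_0}{\ell\,|E_\ell|}\qquad\text{for all }e\in E_\ell .
\end{equation}

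Besides Russo's formula and the Harris and BK inequalities, we use two known results.
\begin{itemize}
\item \emph{Sharpness} \cite{AB,DT}: $\chi<\infty$ if and only if $\beta<\beta_c$.
\item \emph{Conditional association} \cite[Theorem 1.3 and its directed version in Section 3]{BHK}: in independent percolation on a finite directed graph, conditionally on $a\not\to b$, increasing functions of $\Oc(a)$ are positively correlated.
\end{itemize}

\subsection{The structure of this paper}
Section \ref{s:paths} derives three estimates by cutting paths. Section \ref{s:main} reduces Theorem \ref{main} to an upper bound on $\chi(m)$, Proposition \ref{prop}. That bound is proved for $D>3$ in Section \ref{s:high}, and for $D<3$ in Section \ref{s:low} subject to Claim \ref{claim}. Section \ref{s:claim} proves the claim.

\section{A lower bound and two upper bounds}\label{s:paths}

Let $a:=1/\max\{\sigma,\kappa\}>1$ and $\omega_r(e):=1\wedge(\|e\|/r)^a$. Summing over dyadic shells gives, for $r>0$ and $\vep\le1$,
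\begin{equation}\label{omega}
\sum_eJ(e)\omega_r(e)\le\frac Cr,\qquad \sum_{\|e\|\le\vep r}J(e)\omega_r(e)\le\frac{C\vep^{a-1}}r .
\end{equation}
Let $\psi_r(z)$ be the probability that $\|z\|>\rho$, where $\rho$ is uniform on $[r,2r]$. This is a maximum of $1$-Lipschitz functions of $|x|/r^{1/\sigma}$ and $|t|/r^{1/\kappa}$, so
\begin{equation}\label{lip}
|\psi_r(z+e)-\psi_r(z)|\le\omega_r(e).
\end{equation}
Telescoping along a path gives the following rule.
\begin{equation}\label{cut}
\parbox{0.84\textwidth}{If a path has a vertex at distance at least $2r$ from one of its ends, then $\sum\omega_r(w-v)\ge1$, summed over its edges $(v,w)$. If that end is the last vertex $z$, it suffices to sum over the edges with $\|z-w\|<2r$.}
\end{equation}
Because edges point forward in time, the state of an edge $(v,w)$, the connections into $v$ and the connections out of $w$ are independent.

\begin{lem}\label{lower}
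$G(r)\ge c\,(r\wedge\chi)$ for all $r\ge1$.
\end{lem}
\begin{proof}
Let $\varphi(\rho):=\sum_{v\in B_\rho,\,w\notin B_\rho}\P(v\in\Oc_{B_\rho}(0))\,\beta J(w-v)$. By \eqref{omega} and \eqref{lip}, its average over $\rho\in[r/2,r]$ is at most $CG(r)/r$. So either $G(r)\ge cr$, or $\varphi(\rho)\le\frac12$ for some such $\rho$. In the second case, cut paths at their first exit from $B_\rho$. The finite quantity $\chi^T:=\E|\Oc\cap\{t\le T\}|$ then satisfies $\chi^T\le G(r)+\frac12\chi^T$. Hence $\chi\le2G(r)$.
\end{proof}

\begin{lem}\label{pointwise}
If $G(r)\le Cr$ for all $r\ge1$, then the upper bound in Theorem \ref{main}(c) holds.
\end{lem}
\begin{proof}
For $R=1,2,4,\dots$ let $u_R$ be the supremum over $z$ of the probability that some open path from $0$ to $z$ has diameter in $[R,2R)$. Let $R\ge4$ and $\vep\le\frac14$. Apply \eqref{cut} with $r=R/4$ and take expectations. Removing an edge $e$ leaves two pieces of diameter less than $2R$. If $\|e\|\le\vep R$, one of them has diameter at least $R/4$. We bound the probability of that piece by its supremum and sum over the other. If $\|e\|>\vep R$, we bound $J(e)$ by its supremum. This gives
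\[
u_R\le C\vep^{a-1}\frac{G(2R)}R\,(u_{R/4}+u_{R/2}+u_R)+C(\vep R)^{-D-1}G(2R)^2 .
\]
Since $G(2R)\le C(R\wedge\chi)$, a small enough $\vep$ gives $u_R\le C(R\wedge\chi)^2R^{-D-1}$ by induction. Now sum over $R>\|z\|/2$.
\end{proof}

The next lemma replaces the tree-graph inequality below the upper critical dimension. Let
\[
M(g):=\E[1\wedge g|\Oc|]=g\,\chi(1/g).
\]
By reversal, $\Oc$ may be replaced by $\Ic(0)$ in this definition.

\begin{lem}\label{second}
Let $\frac1{D+1}<q<1$, $K\ge1$, $r\ge1$ and $h\ge0$. Suppose that $M(g)\le Kg^{1-q}$ for all $g\ge h$. Let $\Sigma$ be either $\{0\}$ or a ghost set of intensity $h$ in $B_r$, and let $U:=\Oc_{B_r}(\Sigma)$. Then
\[
\E|U|^2\le C_q\,\big(K^{1/q}+hr^{1/q}\big)\,r^{D+1-1/q}\,\E|U| .
\]
\end{lem}
\begin{proof}
Put $\gamma(w):=\sum_y\P(y,y+w\in U)/\E|U|$ and $\Gamma(j):=\sum_{w\in B_j}\gamma(w)$. We must bound $\Gamma(2r)$. Let $j\ge4$. Partition $V$ into congruent boxes $Q$ of diameter at most $j$ and volume of order $j^D$. The inequality $2|U\cap Q||U\cap Q'|\le|U\cap Q|^2+|U\cap Q'|^2$ shows that
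\begin{equation}\label{shift}
\sum_{w\in B_{2j}}\gamma(w+v)\le C\,\Gamma(j)\qquad\text{for all }v\in V.
\end{equation}

Let $y,z\in B_r$ with $\|z-y\|>j$, and let $\rho\in[j/4,j/2]$. Let $I_z$ be the set of vertices from which $z$ can be reached inside $(z+B_\rho)\cap B_r$, and define $I_y$ likewise. These sets are disjoint. Suppose that $y,z\in U$, and follow a path from $\Sigma$ until it first visits $I_y\cup I_z$. We find that $y$ is reached without visiting $I_z$, or that $z$ is reached without visiting $I_y$.

Consider the first case, and let $U^-$ be the set reached from $\Sigma$ inside $B_r\setminus I_z$. Then $y\in U^-$. Moreover, either $I_z$ contains a ghost vertex, or an open edge leads from $U^-\setminus(z+B_\rho)$ to $I_z$. (If $\Sigma=\{0\}$, then $y\in U^-$ forces $0\notin I_z$.) Conditioning on $I_z$ reveals only edges inside $z+B_\rho$ that end in $I_z$. Hence $U^-$ is conditionally dominated by an independent copy $U'$ of $U$, and the first case has probability at most
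\[
\E\bigg[\ind_{\{y\in U'\}}\bigg(1\wedge\sum_{s\in\Ic(z)}\Big[h+\sum_{v\in U'}\beta J(s-v)\ind_{\{\|s-z\|\le\rho<\|v-z\|\}}\Big]\bigg)\bigg].
\]
Average over $\rho$, sum over $y$ with $w=z-y$ fixed, and divide by $\E|U|$. By \eqref{lip} and the concavity of $1\wedge\cdot$, we get $\gamma(w)\le H(w)+H(-w)$, where
\[
H(w):=\E\bigg[1\wedge\sum_{s\in\Ic(0)}\Big[h+\sum_e\beta J(e)\,\omega_{j/4}(e)\,\gamma(w+s-e)\Big]\bigg].
\]
Average $H$ over $B_{2j}$ and use concavity again. With \eqref{omega} and \eqref{shift} this yields
\[
\Gamma(2j)\le\Gamma(j)+Cj^D\,M\big(h+Cj^{-D-1}\Gamma(j)\big).
\]

Let $p:=D+1-1/q>0$ and $b:=C'(K^{1/q}+hr^{1/q})$. If $j\le2r$ and $\Gamma(j)\le bj^p$, the argument of $M$ lies between $h$ and $Cbj^{-1/q}$. Hence $\Gamma(2j)\le bj^p+CKb^{1-q}j^p$. This is at most $b(2j)^p$ when $C'$ is large. Induction from $j=4$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

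The theorem rests on one estimate.

\begin{prop}\label{prop}
If $D\ne3$, then $\chi(m)\le Cm^\zeta$ for all $m>0$ and $\beta\in[\beta_c/2,\beta_c]$.
\end{prop}

It suffices to prove this for integer $m$ and $\beta<\beta_c$. Indeed, the event $\{|\Oc|\ge n\}$ is witnessed by finitely many open edges, so its probability is left-continuous in $\beta$.

\begin{proof}[Proof of Theorem \ref{main} subject to Proposition \ref{prop}]
Let $U:=\Oc_{B_r}(0)$. We first show that
\begin{equation}\label{two}
G(r)\le Cr\qquad\text{and}\qquad \E|U|^2\le Cr^{1/\zeta}G(r).
\end{equation}
Since $u\wedge m\ge u-u^2/m$, the second bound implies
\begin{equation}\label{half}
\E\big[|U|\wedge Cr^{1/\zeta}\big]\ge\tfrac12G(r).
\end{equation}
If $D<3$, the second bound in \eqref{two} is Lemma \ref{second} with $q=\zeta$ and $h=0$. The first then follows from \eqref{half} and Proposition \ref{prop}. If $D>3$, the first bound is \eqref{Ghigh} below. The second follows from the tree-graph bound $\E|U|^2\le G(r)G(2r)^2$, a consequence of the BK inequality.

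(c) The upper bound is Lemma \ref{pointwise}. For the lower bound, let $\|z\|=t^\kappa$. We may assume $t\ge3$, since otherwise a single edge suffices. Take $r=(t/3)^\kappa$. The sets $U$ and $U':=\Ic_{z+B_r}(z)$ are independent. Every edge from $U$ to $U'$ has rate at least $cr^{-D-1}$ and is independent of both sets. As $2/\zeta\le D+1$, \eqref{half} gives
\[
\P(0\to z)\ge\E\big[1-\exp(-cr^{-D-1}|U||U'|)\big]\ge c\,r^{-D-1}G(r)^2 .
\]
Now apply Lemma \ref{lower}.

(b) At $\beta_c$ we have $G(r)\ge cr$. So \eqref{half} and Proposition \ref{prop} give $\chi(n)\asymp n^\zeta$. The result follows, for a large constant $A$, from
\[
\frac{\chi(An)-\chi(n)}{An}\le\P(|\Oc|\ge n)\le\frac{\chi(n)}n .
\]

(a) Suppose that $|\Oc|\le r$ and $\Oc\not\subset B_{2r}$. By \eqref{cut}, $\sum\omega_r(w-v)\ge1$, where the sum runs over open edges $(v,w)$ with $v\in\Oc$ and $|\Oc\cap\{t\le t(v)\}|\le r$. The last two conditions are independent of the edge, and at most $|\Oc|\wedge r$ vertices satisfy them. Hence
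\[
\P(\Oc\not\subset B_{2r})\le\P(|\Oc|>r)+C\chi(r)/r\le Cr^{-1/\delta}.
\]
This gives both upper bounds.

For the first lower bound, call an edge long if its spatial length exceeds $2r$. The long edges out of a vertex have total rate at least $cr^{-\sigma}$. Let $\Oc'$ be the cluster of $0$ without long edges, and let $\pi$ be the probability that an open long edge starts in $\Oc'$. Then
\[
\pi\ge c\,\P(|\Oc'|\ge r^\sigma)\qquad\text{and}\qquad\P(|\Oc|\ge r^\sigma)\le\P(|\Oc'|\ge r^\sigma)+\pi .
\]
So $\pi\ge cr^{-\sigma/\delta}$, and a long edge has an endpoint with $|x|>r$. The second lower bound follows in the same way from edges of duration greater than $r$.
\end{proof}

\section{The proof of Proposition \ref{prop} for $D>3$}\label{s:high}

Let $\beta<\beta_c$. Consider a translation-invariant model with rates at most $\beta J$, two-point function $\tau$ and expected cluster size $\tilde\chi$. Let the rates on $E_\ell$ increase at speed $1/|E_\ell|$ in a parameter $s$. We argue as in \cite{AN}. By Russo's formula, $d\tilde\chi/ds$ is the average over $e\in E_\ell$ of $\sum_{y,z}\P(y\to0,\,e\to z,\,y\not\to z)$. The events $y\to0$ and $e\to z$ are independent. If $y\to z$ holds as well, then a third, disjoint path leads from the first path to the second. The BK inequality therefore gives
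\begin{equation}\label{AN}
-\frac{d}{ds}\frac1{\tilde\chi}\ge1-\frac1{|E_\ell|}\sum_{e\in E_\ell}\nabla(e),\qquad \nabla(e):=\sum_{v,w}\tau(v,0)\tau(v,w)\tau(e,w).
\end{equation}
Note that $\sum_e\nabla(e)=\tilde\chi^3$.

Let $\chi_{[\ell]}$ be the expected cluster size when only edges with $\|e\|\le\ell$ are kept. Starting from this model, switch on $E_{2\ell}$ for $0\le s\le c_0/(2\ell)$, as \eqref{block} permits. By \eqref{AN}, $1/\tilde\chi$ decreases at speed at least $\frac12$ as long as $\tilde\chi^3\le\frac12|E_{2\ell}|$. So for $\ell$ above some constant,
\[
\chi_{[\ell]}>4\ell/c_0\quad\Longrightarrow\quad\chi_{[8\ell]}\ge c\,\ell^{D/3}>32\ell/c_0 .
\]
Iterating would give $\chi=\infty$. Hence
\begin{equation}\label{Ghigh}
G(r)\le\chi_{[2r]}\le Cr,
\end{equation}
and this extends to $\beta_c$ by left-continuity.

Lemma \ref{pointwise} now gives $\tau(0,z)\le C\|z\|^{1-D}$. Convolving this bound twice gives $\nabla(e)\le C\|e\|^{3-D}$. Fix $\ell$ so that $\nabla\le\frac12$ on $E_\ell$. Obtain $\P'$ from $\P$ by lowering the rates on $E_\ell$ by $s/|E_\ell|$, where $s\le c_0/(2\ell)$. By \eqref{AN}, $\E'|\Oc|\le2/s$.

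We finish with the entropy method of \cite{DM,HutTri}. Reveal the edges out of one vertex of $\Oc$ at a time, until $n$ vertices are found or the cluster is exhausted. Each step costs relative entropy at most $Cs^2$. So the law of the exploration under $\P'$ has entropy at most $Cs^2\,\E'|\Oc|\le Cs$ relative to its law under $\P$. Relative entropy bounds the squared Hellinger distance, whence
\[
\P(|\Oc|\ge n)\le2\,\P'(|\Oc|\ge n)+Cs\le\frac4{sn}+Cs .
\]
Take $s=cn^{-1/2}$ and sum over $n\le m$.\qed

\section{The proof of Proposition \ref{prop} for $D<3$}\label{s:low}

From now on $D<3$ and $\beta<\beta_c$. Put
\[
\theta:=\frac D{D+1}\in\Big(\frac12,\frac34\Big).
\]
In a finite set $\Lambda$, place a ghost set of \emph{sources} with intensity $g$ and an independent ghost set of \emph{sinks} with intensity $h$. Define
\[
F_\Lambda(g,h):=-\log\P(\text{no source is connected to a sink inside }\Lambda).
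\]

Order $V$ by time, and break ties lexicographically. This order $\preceq$ is translation invariant and is reversed by $z\mapsto-z$. The words `first' and `last' refer to it. For integer $m$, $\chi(m)$ is the expected number of vertices among the first $m$ of $\Oc$. Let $\chi(m,m')$ be the expected number of such vertices $z$ for which, in addition, $0$ is among the last $m'$ vertices of $\Ic(z)$.

\begin{claim}\label{claim}
For every rectangular box $\Lambda$, all $g,h>0$ and all integers $m,m'\ge1$,
\[
F_\Lambda(g,h)\le C|\Lambda|(gh)^\theta\qquad\text{and}\qquad\chi(m,m')\le C(mm')^{1/(D+1)} .
\]
\end{claim}

We assume the claim in this section. It already gives $\chi(m,m)\le Cm^\zeta$, so our task is to remove the restriction on $\Ic(z)$.

\begin{lem}\label{ranks}
Let $r,\ell\ge1$. Among the first $m$ vertices $z$ of $\Oc$:

(i) the expected number that can be reached by an open path leaving $B_r$ is at most $C\chi(m)^2/r$;

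(ii) the expected number for which $\Ic(z)$ has at most $m'$ vertices later than time $t(z)-(2\ell)^{1/\kappa}$ is at most $(1+C\chi(m)/\ell)\,\chi(m,m')$.
\end{lem}
\begin{proof}
Let $(v,w)$ be an edge of an open path from $0$ to such a $z$. Then $v$ is among the first $m$ vertices of $\Oc$, and $z$ is among the first $m$ vertices of $\Oc(w)$. The first event depends only on edges ending at vertices $\preceq v$. The second depends only on edges starting at vertices $\succeq w$. So (i) follows from \eqref{cut} and \eqref{omega}.

In (ii), every $w\in\Ic(z)$ with $\|z-w\|<2\ell$ is among the last $m'$ vertices of $\Ic(z)$. That event also depends only on edges starting at vertices $\succeq w$. The vertices with $\|z\|<2\ell$ thus contribute at most $\chi(m,m')$. By the second part of \eqref{cut}, the others contribute at most $C\ell^{-1}\chi(m)\chi(m,m')$.
\end{proof}

Call an integer $m$ \emph{regular} if $\chi(j)/\sqrt j\le\chi(m)/\sqrt m$ for all integers $1\le j\le m$. To $m$ we attach a length and a second volume,
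\[
k:=\chi(m),\qquad n:=k^{D+1}/m,
\]
and we define $k',n'$ from $m'$ in the same way. Proposition \ref{prop} says that $n\le Cm$. The next lemma finds, on scale $k$, a connection with incoming volume $n$ and outgoing volume $m$. If $n\gg m$, this is a lopsided connection as in Remark \ref{rk:idea}.

\begin{lem}\label{regular}
There are constants $A_0<A_1$ with the following property. Let $m$ be regular and let $\Sigma$ be a ghost set of intensity $1/n$ in $B_{A_0k}$. Let $S$ consist of those of the first $m$ vertices of $\Oc(\Sigma)$ that lie in $\Oc_{B_{A_1k}}(\Sigma)$. Then $\E|S|\ge cm$.
\end{lem}
\begin{proof}
Put $r=A_0k$. By Lemma \ref{ranks}(i) we can fix $A_0$ so that $\E[|\Oc_{B_{r/2}}(0)|\wedge m]\ge k/2$. Let $U$ be the set reached inside $B_r$ from a ghost set of intensity $1/m$. For $z\in B_{r/2}$, reversal gives
\[
\P(z\in U)=\E\big[1-e^{-|\Ic_{B_r}(z)|/m}\big]\ge\frac k{4m}.
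\]
So $\E|U|\ge cn$.

Regularity gives $k\ge\sqrt m$ and $M(g)\le2k\sqrt{g/m}$ for $g\ge1/m$. Lemma \ref{second} with $q=\frac12$ then gives $\E|U|^2\le Cn\,\E|U|$. By the Paley--Zygmund inequality, $\P(|U|\ge cn)\ge c$.

Thus sources of intensity $1/m$ reach sinks of intensity $1/n$ inside $B_r$ with probability at least $c$. Reversal exchanges the two intensities, so $\E[|\Oc_{B_r}(\Sigma)|\wedge m]\ge cm$.

Finally, each of the first $m$ vertices of $\Oc(\Sigma)$ is among the first $m$ vertices of $\Oc(y)$ for some $y\in\Sigma$. By Lemma \ref{ranks}(i), the expected number of them outside $S$ is at most
\[
\frac{|B_r|}n\cdot\frac{Ck^2}{(A_1-A_0)k}\le\frac{Cm}{A_1-A_0}.
\]
Take $A_1$ large.
\end{proof}

Next we glue such a connection to a reversed one.

\begin{lem}\label{glue}
There is a constant $A_2$ such that, if $m'\le m$ are regular and $n'\ge A_2m$, then
\[
F_{B_{A_2k}}(1/n,1/n')\ge c\,k^D(nn')^{-\theta}.
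\]
\end{lem}
\begin{proof}
Let $\ell:=A(mm')^{1/(D+1)}$, where the constant $A\ge1$ is chosen below. If $A_2\ge A^{D+1}$, then $\ell\le k'\le k$. Call a vertex $w$ \emph{heavy} if $\Oc(w)$ has more than $m$ vertices earlier than time $t(w)+(2\ell)^{1/\kappa}$.

Take $\Sigma$ and $S$ from Lemma \ref{regular}. Let $\Delta$ be an independent ghost set of intensity $1/n'$ in $V$. Tile $V$ by translates of $B_{A_0k'}$, with a uniformly random offset. For a tile $W=y+B_{A_0k'}$, consider those of the last $m'$ vertices of $\Ic(\Delta\cap W)$ that reach $\Delta\cap W$ inside $y+B_{A_1k'}$. By Lemma \ref{regular} and reversal, their expected number is at least $cm'$. By Lemma \ref{ranks}(ii), reversal and Claim \ref{claim}, the expected number of them that are not heavy is at most
\[
\frac{|W|}{n'}\Big(1+\frac{Ck'}\ell\Big)\chi(m',m)\le\frac{Ck'^D}{n'}\cdot\frac{k'}\ell\cdot\frac\ell A=\frac{Cm'}A .
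\]
Fix $A$ so that this is at most half of the lower bound. Let $T$ be the set of heavy vertices obtained in this way from all tiles. Each vertex is obtained from at most $C$ tiles, and $T$ is stationary. Hence $\P(w\in T)\ge cm'/k'^D$.

Call an edge $(v,w)$ \emph{good} if $v\in S$, $w\in T$ and $w-v\in E_\ell$. An open good edge connects $\Sigma$ to $\Delta$ inside $B_{A_2k}$, provided that $A_2\ge3A_1+4$. Apart from the ghost sets and the offset, the event $v\in S$ depends only on edges ending by time $t(v)$. The event $w\in T$ depends only on edges starting at time $t(w)$ or later. So the expected number of open good edges is at least
\begin{equation}\label{EZ}
c\,m\cdot\frac1\ell\cdot\frac{m'}{k'^D}\ge c\,\frac{(mm')^\theta}{k'^D}=c\,k^D(nn')^{-\theta}.
\end{equation}

It remains to turn this expectation into a probability. Recall that edges in $E_\ell$ last between $L$ and $2L$ time units. For $s\in L\Z$, let $N_s$ count the open good edges with $t(v)<s\le t(w)$. Every open good edge is counted at least once.

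Condition on everything except the edges that cross time $s$ in this sense. This determines which of those edges are good. At most $Cm'$ vertices of $T$ lie within distance $4\ell$ of any given vertex. So $N_s$ is conditionally a sum of independent indicators, with mean at most $Cmm'\ell^{-D-1}\le C$. It follows that $\P(N_s>0)\ge c\,\E N_s$.

Finally, at most $C$ of the $N_s$ are positive in any configuration. Indeed, let $(v,w)$ be counted in $N_s$. Then $\Oc(w)\subset\Oc(\Sigma)$, and $w$ is heavy. So the first $m$ vertices of $\Oc(\Sigma)$ are all earlier than time $t(w)+(2\ell)^{1/\kappa}$. Hence $N_{s'}=0$ for $s'>s+CL$.

The probability that an open good edge exists is therefore at least $c\sum_s\P(N_s>0)\ge c\sum_s\E N_s$. Now use \eqref{EZ} and $-\log(1-p)\ge p$.
\end{proof}

Two glued connections can be joined by an edge much longer than $k$. We record the effect on the boxes
\[
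Q_i:=[0,2^{\lfloor i/\sigma\rfloor})^d\times[0,2^{\lfloor i/\kappa\rfloor}),\qquad f_i:=F_{Q_i}/|Q_i| .
\]
We have $|Q_i|\asymp2^{iD}$. The box $Q_{i+1}$ is a disjoint union of translates of $Q_i$, with at least two layers in the time direction. By independence of these translates, $f_{i+1}\ge f_i$.

\begin{lem}\label{gain}
There is a constant $A_3$ with the following property. Let $m'\le m$ be regular, with $A_3\sqrt{nm}\le n'\le n/A_3$. Let $i$ be the least integer with $2^{i(D+1)}\ge n'^2$. Then
\[
f_{i+1}(1/n,1/n)\ge f_i(1/n,1/n)+c\,n^{-2\theta}.
\]
\end{lem}
\begin{proof}
The hypothesis gives $n'\ge A_3^3m$ and $2^{i(D+1)}\ge A_3^2k^{D+1}$. So for large $A_3$, Lemma \ref{glue} applies, and some $Q_{i_0}$ with $i_0\le i$ and $2^{i_0}\asymp k$ contains a translate of $B_{A_2k}$. Hence $f_i(1/n,1/n')\ge c(nn')^{-\theta}$.

Put $u:=(n'/n)^\theta$, so that $u\asymp|Q_i|(nn')^{-\theta}$. Let $N$ be the number of vertices reached inside $Q_i$ from sources of intensity $1/n$. Then $\E[e^{-hN}]=\exp(-F_{Q_i}(1/n,h))$. The preceding bound and Claim \ref{claim} give, for any $A\ge1$,
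\[
\E[1-e^{-N/n'}]\ge cu,\qquad \E[1-e^{-AN/n'}]\le CA^\theta u .
\]
By the second inequality, the event $\{N\le n'/A\}$ contributes at most $CA^{\theta-1}u$ to the first expectation. So $\P(N>n'/A)\ge cu$ for a suitable constant $A$.

Now add sinks of intensity $1/n$. By Claim \ref{claim}, a source reaches a sink inside $Q_i$ with probability at most $Cu^2$. If $A_3$ is large, then $u$ is small. So with probability at least $cu$ we have $N>n'/A$ and no such connection. By reversal, the same holds for the number of vertices that reach a sink.

Condition on there being no connection inside any of the translates that form $Q_{i+1}$. Choose two translates in consecutive time layers. With conditional probability at least $cu^2$, the earlier one has $n'/A$ vertices reached from a source, and the later one has $n'/A$ vertices that reach a sink. Each edge between these two sets has rate at least $c2^{-i(D+1)}\ge c/n'^2$. So one of them is open with probability at least $c$. It follows that
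\[
f_{i+1}(1/n,1/n)-f_i(1/n,1/n)\ge\frac{cu^2}{|Q_{i+1}|}\ge c\,n^{-2\theta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop} for $D<3$ subject to Claim \ref{claim}]
Since $\chi<\infty$, some integer $m$ maximizes $\chi(m)m^{-\zeta}$. Call the maximum $\Psi$. We must bound it by a constant. As $\zeta=2/(D+1)>\frac12$, this $m$ is regular, and $n/m=\Psi^{D+1}$.

By Claim \ref{claim}, $f_i(1/n,1/n)\le Cn^{-2\theta}$ for all $i$. So the conclusion of Lemma \ref{gain} holds for fewer than $N_0$ values of $i$, where $N_0$ is a constant. We produce $N_0$ such values when $\Psi$ is large.

Let $b(j):=\chi(j)/\sqrt j$. Then $b(1)=1$, $b(j+1)\le2b(j)$ and $b(m)\ge\Psi$. For $1/\Psi<\lambda\le\frac12$, let $m'$ be the least integer with $b(m')\ge\lambda b(m)$. This $m'\le m$ is regular, and $b(m')\le2\lambda b(m)$. Maximality of $m$ gives $b(m')\le b(m)(m'/m)^{\zeta-1/2}$, so $m'\ge\lambda^{1/(\zeta-1/2)}m$. Since $n'=b(m')^{D+1}m'^{(D-1)/2}$, there is a constant $C_1$ such that
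\[
\lambda^{C_1}\le n'/n\le2\lambda .
\]

Define $\lambda_1:=1/(2A_3)$ and $\lambda_{j+1}:=2^{-D-2}\lambda_j^{C_1}$ for $j<N_0$. Suppose that $\Psi$ exceeds a constant determined by $\lambda_{N_0}$. Then each $\lambda_j$ gives an $m'$ that satisfies the hypotheses of Lemma \ref{gain}. The resulting values of $n'$ differ by factors of at least $2^{D+1}$, so the values of $i$ are distinct. This is a contradiction.
\end{proof}

\section{The proof of Claim \ref{claim}}\label{s:claim}

\subsection{Two ghost fields on a finite graph}
Consider any finite directed graph with edge rates $j_e$. Let the sources $\Sigma$ and the sinks $\Delta$ have vertex-dependent intensities $g_y$ and $h_z$. Put
\[
\Dc:=\{\Sigma\not\to\Delta\},\qquad F:=-\log\P(\Dc),\qquad X:=\Oc(\Sigma),\qquad Y:=\Ic(\Delta),
\]
and let $Z$ be the complement of $X\cup Y$. We write $\langle\cdot\rangle$ for expectation given $\Dc$, and $X_z,Y_y$ for the indicators of $z\in X$ and $y\in Y$. For constant intensities, $e^{-F}=\E e^{-h|X|}=\E e^{-g|Y|}$. So $F(g,h)$ is increasing and concave in each variable, and it vanishes on the axes.

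\begin{lem}\label{finite}
(i) We have $c(y,z):=\langle X_z\rangle\langle Y_y\rangle-\langle X_zY_y\rangle\ge0$, and
\[
\frac{\partial F}{\partial g_y}=\langle Y_y\rangle,\quad
\frac{\partial F}{\partial h_z}=\langle X_z\rangle,\quad
\frac{\partial F}{\partial j_{(z,y)}}=\langle X_zY_y\rangle,\quad
\frac{\partial^2F}{\partial g_y\partial h_z}=\langle\ind_{\{z\in\Oc_Z(y)\}}\rangle+c(y,z).
\]

(ii) For constant intensities and any linear order $\preceq$ of the vertices,
\[
F(g,h)\ge\frac{gh}{e^2}\;\E\,\#\Big\{(y,z):\ y\to z,\ \ |\Oc(y)\cap\{\preceq z\}|\le\frac1h,\ \ |\Ic(z)\cap\{\succeq y\}|\le\frac1g\Big\}.
\]
\end{lem}
\begin{proof}
(i) The first derivatives are instances of Russo's formula. Adding a source at $y$ destroys the event $\Dc\cap\{z\in X\}$ exactly when $y\in Y$. It creates this event exactly when $\Dc$ holds and $z\in\Oc_Z(y)$. The quotient rule now gives the mixed derivative.

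Represent the ghost sets by edges from one extra vertex and to another. Conditional association then applies to $X$ given $\Dc$. Given $\Dc$ and $X$, the probability of $y\in Y$ is the unconditioned probability that $y$ reaches a sink without visiting $X$. This decreases in $X$, so $c(y,z)\ge0$.

(ii) Let $\mathcal A:=\{y\to z,\ y\not\to\Delta,\ \Sigma\not\to z\}$, so that $\langle\ind_{\{z\in\Oc_Z(y)\}}\rangle=\P(\mathcal A\mid\Dc)$. We show that this is at least $\P(\mathcal A)$.

Split $\mathcal A$ according to the value $B$ of $\Oc(y)\cap\Ic(z)$. Each part is an intersection of two events. The first says that, inside $B$, every vertex is reached from $y$ and reaches $z$. The second says that $B$ has no source or sink, and that no nontrivial open path without edges inside $B$ leads from $B$ to $B$, from $B$ to $\Delta$, or from $\Sigma$ to $B$. The first depends only on the edges inside $B$. The second is decreasing in the remaining variables. On their intersection, $\Dc$ coincides with the event that no source reaches a sink outside $B$. That event is also decreasing in the remaining variables, and it contains $\Dc$. The Harris inequality gives $\P(\mathcal A\cap\Dc)\ge\P(\mathcal A)\P(\Dc)$.

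Together with (i), this shows that for arbitrary intensities
\[
\frac{\partial^2F}{\partial g_y\partial h_z}\ge\E\Big[\ind_{\{y\to z\}}\exp\Big(-\sum_{v\in\Oc(y)}h_v-\sum_{v\in\Ic(z)}g_v\Big)\Big].
\]
Raise the $h_z$ from $0$ to $h$ one at a time in increasing order, and the $g_y$ from $0$ to $g$ in decreasing order. This writes $F(g,h)$ as a sum over $(y,z)$ of double integrals of the mixed derivative. In the term for $(y,z)$, sinks occur only at vertices $\preceq z$ and sources only at vertices $\succeq y$. This proves (ii).
\end{proof}

The next lemma says that if $F$ is nearly bilinear, then it keeps growing bilinearly up to much stronger fields.

\begin{lem}\label{extend}
Let $g,h,b>0$ and $0<\vep\le\frac1{200}$. Suppose that $|F(ug,vh)-buv|\le\vep b$ for all $u,v\in[1,3]$. Then $F(Ag,Ah)\ge A^2b/15$, where $A:=1/(200\vep)$.
\end{lem}
\begin{proof}
Let $f(u,v):=F(ug,vh)$. At the intensities $(ug,vh)$ define
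\begin{gather*}
P:=gh\Big\langle\sum_y|\Oc_Z(y)|\Big\rangle,\qquad
P^+:=gh\Big\langle\sum_y|\Oc_Z(y)|\,(1\wedge h|\Oc_Z(y)|)\Big\rangle,\\
P^-:=gh\Big\langle\sum_z|\Ic_Z(z)|\,(1\wedge g|\Ic_Z(z)|)\Big\rangle.
\end{gather*}
We claim that
\begin{align}
P&\le f_{uv},\label{e1}\\
f(u+1,v+1)-f-f_u-f_v&\le P-\tfrac13P^\pm,\label{e2}\\
f(A,A)&\ge e^{-2}A^2\,(P-AP^+-AP^-).\label{e3}
\end{align}
Lemma \ref{finite}(i) gives \eqref{e1}.

For \eqref{e2}, add independent sources of intensity $g$ and sinks $\Delta'$ of intensity $h$. There is still no connection exactly when the new sinks avoid $X$ and the new sources avoid $Y\cup\Ic_Z(\Delta')$. So
\[
e^{f(u,v)-f(u+1,v+1)}=\big\langle\exp(-h|X|-g|Y|-g|\Ic_Z(\Delta')|)\big\rangle ,
\]
where the average includes $\Delta'$. Apply Jensen's inequality. We have $f_u=g\langle|Y|\rangle$ and $f_v=h\langle|X|\rangle$, and the mean of $|\Ic_Z(\Delta')|$ over $\Delta'$ is $\sum_y(1-e^{-h|\Oc_Z(y)|})$. Since $1-e^{-s}\le s-\frac13s(1\wedge s)$, we get \eqref{e2} for $P^+$. The proof for $P^-$ is symmetric.

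For \eqref{e3}, note that given $X$ and $Y$, the edges inside $Z$ have their original law. Passing to a subgraph can only decrease $F$. So we may apply Lemma \ref{finite}(ii) to the graph induced on $Z$, at intensities $(Ag,Ah)$, and average over $Z$. The bound $\ind_{\{Ah|\Oc_Z(y)|>1\}}\le A(1\wedge h|\Oc_Z(y)|)$ and its analogue for $\Ic_Z(z)$ give \eqref{e3}.

Now average over $(u,v)\in[1,2]^2$. By hypothesis, the average of $f_{uv}$ is at most $(1+4\vep)b$, and that of the left side of \eqref{e2} is at least $(1-6\vep)b$. So the average of $P$ is at least $(1-6\vep)b$, and those of $P^\pm$ are at most $30\vep b$. By \eqref{e3},
\[
f(A,A)\ge e^{-2}A^2b\,(1-6\vep-60A\vep)\ge A^2b/15.\qedhere
\]
\end{proof}

\subsection{A Hamilton--Jacobi inequality}
Consider the torus $(\Z/N\Z)^{d+1}$, with the edges of displacement $e$ at rate $\beta J(e)$ for $|e|_\infty<N/2$. Let $\bar F:=F/N^{d+1}$. We prove that
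\begin{equation}\label{torus}
\Psi:=\sup_{g,h>0}\frac{\bar F(g,h)}{(gh)^\theta}\le C\qquad\text{for all }N\ge N(\beta).
\end{equation}

Lifting an exploration of the torus cluster to $V$ shows that its expected size is at most $\chi$. By Jensen's inequality, $\bar F\le\min\{g,h,\chi gh\}$. Since $\frac12<\theta<1$, the supremum is attained at some $(g,h)$. Suppose that $\Psi\ge1$, and put $F_0:=\bar F(g,h)$ and $R:=gh/F_0$. From $F_0\le\sqrt{gh}$ we get $gh\le1$, and so $1/\chi\le R\le1/\Psi$.

Let $T$ be a large constant, to be fixed in Step 3 below, and put $\ell:=c_0/(TR)$. If $\Psi$ is large, then $\ell\ge1$. Also $\ell\le c_0\chi/T$, so $E_\ell$ fits in the torus when $N$ is large. For $s\in[0,T]$, lower the rate of each edge with displacement in $E_\ell$ by $sR/|E_\ell|$, as \eqref{block} permits. Write $\bar F^{s}$ for the resulting function, and set
\[
f(s;u,v):=\bar F^{s}(ug,vh)/F_0 .
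\]
This function is smooth and decreasing in $s$. It satisfies
\begin{equation}\label{norm}
f(0;1,1)=1,\qquad f(s;u,v)\le(uv)^\theta .
\end{equation}
By Lemma \ref{finite}(i) and translation invariance,
\[
-\frac1R\,\partial_s\bar F^s=\partial_g\bar F^s\,\partial_h\bar F^s-\frac1{|E_\ell|}\sum_{e\in E_\ell}c(e,0),\qquad
0\le\sum_{e\in E_\ell}c(e,0)\le\partial_g\partial_h\bar F^s .
\]
In terms of $f$ this reads
\begin{equation}\label{HJ}
f_uf_v-\nu f_{uv}\le-f_s\le f_uf_v,\qquad \nu:=\frac1{F_0|E_\ell|}\le\frac{CT^DR^D}{F_0}=\frac{CT^D}{\Psi^{D+1}}.
\end{equation}
The last equality uses $(1-\theta)D=\theta$. We show that $\nu$ cannot be smaller than a positive constant depending only on $T$ and $\theta$. This will prove \eqref{torus}.

\medskip\noindent\emph{Step 1: a point where $f(T;\cdot,\cdot)$ is large.}
Solve $u'(s)=\frac12(f_u+f_v)(s;u,u)$ with $u(0)=1$. The right side is bounded and nonnegative. By the upper bound in \eqref{HJ},
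\[
\frac d{ds}f(s;u,u)\ge2(u')^2-f_uf_v\ge(u')^2.
\]
So $w:=u(T)\ge1$ satisfies
\begin{equation}\label{char}
f(T;w,w)\ge1+(w-1)^2/T .
\end{equation}
By \eqref{norm} and $\theta<1$, we have $w\le W$ for some $W=W(T,\theta)$. Put $\lambda:=1+1/W$.

\medskip\noindent\emph{Step 2: if $\nu$ is small, then $f(T;1,1)\le\lambda/T$.}
Suppose not. By concavity in each variable and monotonicity in $s$,
\begin{equation}\label{start}
f(s;u,v)\ge\lambda uv/T\qquad\text{on }[0,T]\times[0,1]^2 .
\end{equation}
Choose a smooth, convex, nondecreasing function $\Theta\ge1$ on $[0,\infty)$ with $\Theta(y)=y$ for $y\ge\lambda$. Then $\Theta-y\Theta'$ is nonnegative, and it vanishes unless $\Theta\le\lambda$. Define
\[
y:=\frac{\lambda T(u+v)}s,\qquad \rho:=\frac s\lambda\,\Theta(y),\qquad \Phi:=\frac{uv}\rho .
\]
Since $\rho_u,\rho_v\ge0$ and $(u\rho_u+v\rho_v)/\rho=y\Theta'/\Theta$, we have
\begin{equation}\label{sub}
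\Phi_u\Phi_v=\frac{uv}{\rho^2}\Big(1-\frac{u\rho_u}\rho\Big)\Big(1-\frac{v\rho_v}\rho\Big)
\ge\frac{uv}{\rho^2}\,\frac{\Theta-y\Theta'}\Theta\ge\frac{uv}{\rho^2}\,\frac{\Theta-y\Theta'}\lambda=-\Phi_s .
\end{equation}

As $2\theta>1$, we can fix $\vep\in(0,1)$ with $\vep^{2\theta}<\vep/(4T)$. Let $K\ge1$ bound the second derivatives of $\Phi$ in $(u,v)$ on $[\vep T,T]\times[0,1]^2$. It depends only on $T$ and $\theta$. We show that on this set
\[
H:=f-\Phi+3K\nu\,(T+1-s)>0 .
\]
We have $f=\Phi=0$ on the axes. When $s=T$ or $u=1$ or $v=1$, we have $\rho\ge T/\lambda$, and so $f\ge\Phi$ by \eqref{start}.

If $H$ is not positive everywhere, take the largest $s$ at which it vanishes. The zero is an interior minimum in $(u,v)$, and $H_s\ge0$ there. At this point $f_u=\Phi_u$ and $f_v=\Phi_v$, and the Hessian of $f-\Phi$ is positive semidefinite. Its diagonal entries are at most $K$, because $f_{uu},f_{vv}\le0$. So its off-diagonal entry is at most $K$ as well, and $f_{uv}\le2K$. Now \eqref{HJ} and \eqref{sub} give $H_s\le2K\nu-3K\nu<0$, which is impossible.

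At $(s;u,v)=(\vep T;\vep,\vep)$ we have $\Phi=\vep/(2T)$. So $H>0$ and \eqref{norm} give
\[
\frac\vep{2T}-3K\nu(T+1)\le\vep^{2\theta}<\frac\vep{4T}.
\]
This fails for small $\nu$, which completes Step 2.

\medskip\noindent\emph{Step 3: the contradiction.}
By Step 2 and concavity, $f(T;u,v)\le(1+1/w)uv/T$ for all $u,v\ge1$. Comparing with \eqref{char} gives $w\ge T/3$. Concavity and \eqref{char} also give $f(T;u,v)\ge(1-2/w)uv/T$ for $u,v\le w$.

So for large $T$, Lemma \ref{extend} applies to $f(T;\cdot,\cdot)$, which is a constant multiple of a rescaled $F$. We use it with both intensities equal to $w/3$, with $b=w^2/(9T)$, and with $\vep=18/w$. By monotonicity and \eqref{norm}, it gives an absolute constant $c>0$ such that
\[
w^{4\theta}\ge f(T;w^2,w^2)\ge3c\,w^4/T\ge c\,w^3 .
\]
Since $4\theta<3$ and $w\ge T/3$, this is false when $T$ is a large enough constant. We fix $T$ accordingly, and \eqref{torus} follows.

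\begin{proof}[Proof of Claim \ref{claim}]
As $N\to\infty$, the torus contains $(1-o(1))N^{d+1}/|\Lambda|$ disjoint translates of $\Lambda$. They are independent, so \eqref{torus} gives the first bound.

For the second, apply Lemma \ref{finite}(ii) to $\Lambda=B_r$ with $h=1/m$ and $g=1/m'$. Confining paths to $B_r$ only makes clusters smaller, and any given open path lies in a large enough box. Dividing by $|B_r|$ and letting $r\to\infty$, we obtain
\[
\frac{\chi(m,m')}{e^2\,mm'}\le C(mm')^{-\theta}.
\]
Since $1-\theta=1/(D+1)$, this proves the claim, and with it Theorem \ref{main}.
\end{proof}

\end{document}
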